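\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\OO{\mathcal{O}}
\def\an{\mathrm{an}}
\def\spr{\mathrm{sp}}
\def\Gm{\mathbf{G}_{\mathrm m}}
\def\hGm{\hat{\mathbf{G}}_{\mathrm m}}
\def\hGa{\hat{\mathbf{G}}_{\mathrm a}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}

\begin{document}
\title{Formal groups of arbitrary height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
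We classify all commutative formal Lie groups over $\OO_C$, where $C/\Q_p$ is algebraically closed and spherically complete with value group $\R_{>0}$. They are anti-equivalent to the compact subgroups of Berkovich affine spaces which span the ambient space. In finite height this is the classification of Scholze and Weinstein, and the compact subgroup is the dual Tate module. The functor is fully faithful over the integers of every complete extension of $\Q_p$. Over every algebraically closed one, compact subgroups classify a natural class of rigid-analytic groups. As applications, every formal group over $\OO_C$ is a limit of $p$-divisible groups of the same dimension, and every compact subring of $C$ is the endomorphism ring of a one-dimensional formal group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about formal groups over $p$-adic valuation rings, with no restriction on the height. By a \emph{formal group} we mean a commutative formal Lie group of finite dimension. All fields are complete nonarchimedean extensions of $\Q_p$. The letter $K$ denotes an arbitrary such field, and $C$ an algebraically closed one.

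Scholze and Weinstein, \cite[Theorem B]{SW}, showed that $p$-divisible groups over $\OO_C$ are classified by lattices, as complex tori are. For connected groups, their theorem reads as follows. If $F$ is a formal group of finite height over $\OO_C$, then differentiation embeds $\Hom(F,\hGm)$ into the cotangent space $V=(\Lie F\otimes C)^\vee$. This gives an anti-equivalence between such groups and finite-dimensional vector spaces $V$ with a finitely generated $\Z_p$-submodule spanning $V$.

Finite height is a strong restriction. On a general formal group, multiplication by $p$ is not a finite map, and its kernel on the generic fibre may be trivial or infinite. The Tate module therefore carries too little information. Our purpose is to show that the classification nevertheless extends to all formal groups, once the lattice is allowed to be any compact subgroup of the analytic vector space.

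Let $V$ be a finite-dimensional $K$-vector space and $V^\an$ the associated Berkovich space. For $M\subset V^\an$ and an extension $K'/K$, let $M(K')$ be the set of vectors in $V\otimes K'$ which lie over a point of $M$. We call $M$ a \emph{compact subgroup} if it is compact and every $M(K')$ is a subgroup. We say that $M$ \emph{spans} if no nonzero linear form vanishes on it. The \emph{pairs} $(V,M)$ form a category, whose morphisms are the linear maps preserving the compact subgroups.

Now let $F$ be a formal group over $\OO_K$, and $V=(\Lie F\otimes K)^\vee$. Its \emph{character group} is
\[
M(F)=\{a\in V^\an \mid \exp\langle a,\log_F(x)\rangle \text{ has integral coefficients}\}\ .
\]
Thus $M(F)(K')=\Hom_{\OO_{K'}}(F,\hGm)$, and $M(F)$ is the generic fibre of the Cartier dual of $F$. For example, $M(\hGm)=\Z_p$, while $M(\hGa)$ is the closed disc of radius $|p|^{1/(p-1)}$. Our first result says that no information is lost in passing to this set.

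\begin{thma} For every $K$, the contravariant functor $F\mapsto (V,M(F))$ from formal groups over $\OO_K$ to pairs is fully faithful, and $M(F)$ spans.
\end{thma}

Our main result describes the image. We call $C$ \emph{large} if it is spherically complete and $|C^\times|=\R_{>0}$. Every field has a large extension.

\begin{thmb} If $C$ is large, then $F\mapsto (V,M(F))$ is an anti-equivalence between formal groups over $\OO_C$ and pairs $(V,M)$ in which $M$ spans. Conversely, if this functor is an anti-equivalence for an algebraically closed field $C$, then $C$ is large.
\end{thmb}

Over a large field, $M(F)$ is determined by the abstract subgroup $\Lambda(F)=\Hom(F,\hGm)$ of $V$. It follows that every formal group over $\OO_C$ is a cofiltered limit of $p$-divisible groups of the same dimension (Corollary \ref{limit}).

Over a field such as $\mathbb{C}_p$, every pair still defines a group, but the underlying space need not be a polydisc. Call a commutative analytic group over $C$ \emph{of formal type} if it is connected and is an increasing union of affinoid subgroups, each relatively compact in the next. Examples are the generic fibres of formal groups, the additive group $\A^1$, and the connected $p$-divisible rigid-analytic groups of Fargues, \cite{Fargues}. The character group of such a group is defined as before, using homomorphisms to the generic fibre of $\hGm$.

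\begin{thmc} For every algebraically closed $C$, the character group gives an anti-equivalence between groups of formal type over $C$ and all pairs $(V,M)$.
\end{thmc}

In dimension one, the compact subgroups can be listed. Write $B_s=\{a\in C\mid |a|\leq s\}$. Call a subgroup $\Lambda\subset C$ a \emph{lattice} of radius $\varrho\geq 0$ if it contains $B_\varrho$ and $\Lambda/B_\varrho$ is compact. Here $C/B_\varrho$ has the group topology defined by the $B_s$ with $s>\varrho$. Thus the lattices of radius $0$ are the compact $\Z_p$-submodules of $C$. The \emph{capacity} of $\Lambda$ is the infimum of $\sup_\Lambda|Q|^{1/\deg Q}$ over all monic nonconstant polynomials $Q$.

\begin{thmd} Let $C$ be large. Then $F\mapsto\Lambda(F)$ is a bijection between strict isomorphism classes of one-dimensional formal group laws over $\OO_C$ and lattices of capacity $|p|^{1/(p-1)}$. Isomorphism classes correspond to nonzero lattices up to scaling, and
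\[
\Hom(F,F')=\{c\in C\mid c\Lambda(F')\subset\Lambda(F)\}\ .
\]
The group $F$ has finite height $h$ if and only if $\Lambda(F)$ is a free $\Z_p$-module of rank $h$. The logarithm of $F$ is bounded if and only if $\Lambda(F)$ has positive radius.
\end{thmd}

In finite height, the endomorphism ring of a one-dimensional formal group is finite over $\Z_p$, by a theorem of Lubin, \cite{Lubin}. In contrast, Theorem D attaches to every compact subring $R\subset C$ a formal group with unbounded logarithm and endomorphism ring $R$. For instance, there is an analogue of the Lubin--Tate group for $R=\Z_p[[t]]$ (Corollary \ref{endo}).

The proofs use no Dieudonn\'e theory. The set $M(F)$ is the spectrum of the Banach algebra of distributions on $F$, and the difficulty is that the norm of this algebra is in general not equivalent to its spectral norm. The key estimate, Proposition \ref{overconv}, controls the discrepancy: on a polydisc of fixed radius $r<1$, the convergence of a character follows from bounds on \emph{finitely many} of its coefficients. This gives Theorem A. For the existence theorems, we show that a compact subgroup $M$ has arbitrarily small neighbourhoods which are finite unions of cosets of a formal group $E$. We then apply the key estimate to $E$, so that the roles of $V$ and its dual are exchanged.

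We now describe the relation to earlier work. Cartier's theory, cf.\ \cite{Zink}, classifies formal groups over any ring by semilinear data. A classification by characters was known, as far as we are aware, only when multiplication by $p$ is finite. In that case, building on Tate, \cite{Tate}, Fargues proved full faithfulness and the corresponding case of Theorem C, \cite{Fargues}; Gerth, \cite{Gerth}, has extended this theory to families. Essential surjectivity in finite height is due to Scholze and Weinstein, for every algebraically closed $C$. Theorem B shows that this independence of the field is special to their situation.

We borrow two ideas from these works: the smoothness of the reduction of an affinoid group, and the use of spherical completeness to find coordinates on a limit, cf.\ \cite[\S 5.2]{SW}. The polynomials $P_\alpha$ below are those of the $p$-adic Fourier theory of Amice, Katz, and Schneider--Teitelbaum, \cite{Amice}, \cite{Katz}, \cite{ST}, and Proposition \ref{fourier} extends their expansions to all formal groups. Lemma \ref{shilov} is a nonarchimedean form of Shilov's argument on boundaries.

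Two questions are left open. Over a field which is not large, a pair comes from a formal group exactly when the group given by Theorem C is an open unit polydisc, and we have no closed criterion for this in terms of $M$. Also, we do not list the compact subgroups in higher dimension. They need not be linear, as the example $\{(a,b)\mid |a|\leq 1,\ |b-a^p|\leq|p|\}$ shows.

Section 2 treats compact subgroups. Theorem A is proved in Section 3, Theorems B and C in Section 4, and Theorem D and the applications in Section 5.

\section{Compact subgroups of affine space}

In this section $V$ is a finite-dimensional vector space over $C$. Affinoid groups are always strictly affinoid.

\subsection{Norms and base change}

Write $C[V]$ for the ring of polynomial functions on $V$. For a compact set $S\subset V^\an$, write $\|P\|_S=\max_S|P|$, and let $S_{C'}$ be the preimage of $S$ in $V_{C'}^\an$. It is again compact.

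A family $(e_i)$ in a normed space is \emph{$\kappa$-orthogonal} if $\|\sum\lambda_ie_i\|\geq\kappa^{-1}\max\|\lambda_ie_i\|$. We use two standard facts, cf.\ \cite[Chapter 2]{BGR}, \cite{vanRooij}.
\begin{enumerate}
\item[(N1)] For any $\kappa>1$, a finite-dimensional normed space has a $\kappa$-orthogonal basis adapted to a given flag. Over a large field it has an orthonormal basis.
\item[(N2)] If $(e_i)$ is $\kappa$-orthogonal, then $\|\sum z_i\otimes e_i\|\geq\kappa^{-1}\max\|z_i\|\,\|e_i\|$ for the tensor product seminorm with any other seminormed space.
\end{enumerate}

\begin{lemma}\label{basechange} The seminorm $\|\cdot\|_{S_{C'}}$ on $C[V]\otimes_CC'$ is the tensor product of $\|\cdot\|_S$ and the absolute value of $C'$.
\end{lemma}

\begin{proof} It is clearly bounded by the tensor product seminorm. Conversely, write $P=\sum P_i\otimes c_i$ with $(c_i)$ $\kappa$-orthogonal, and let $x\in S$. As $C$ is algebraically closed, the tensor product norm on $\mathscr{H}(x)\otimes_CC'$ is multiplicative, \cite[Corollaire 3.14]{Poineau}. It therefore defines a point $x'\in S_{C'}$, and $|P(x')|\geq\kappa^{-1}\max|P_i(x)||c_i|$ by (N2). Take the supremum over $x$, and let $\kappa\to1$.
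\end{proof}

\subsection{Polynomial convexity}

\begin{lemma}\label{shilov} Let $S_1,S_2\subset V^\an$ be nonempty compact sets with $\|\cdot\|_{S_1}=\|\cdot\|_{S_2}$. Then $S_1\cap S_2\neq\emptyset$.
\end{lemma}

\begin{proof} Consider pairs of nonempty closed subsets $Z_i\subset S_i$ with $\|\cdot\|_{Z_1}=\|\cdot\|_{Z_2}$. By compactness, the seminorm of the intersection of a chain is the infimum of the seminorms. Hence there is a minimal pair.

Let $P$ be a polynomial with $c=\|P\|_{Z_i}>0$, and put $Z_i'=\{x\in Z_i\mid |P(x)|=c\}$. For every polynomial $Q$,
\[
\|Q\|_{Z_i'}=\lim_{n\to\infty}c^{-n}\|P^nQ\|_{Z_i}\ ,
\]
which does not depend on $i$. By minimality $Z_i'=Z_i$. So every $|P|$ is constant on $Z_1\cup Z_2$, which is therefore a single point.
\end{proof}

\begin{prop}\label{convex} Let $M\subset V^\an$ be a compact subgroup. Then
\[
M=\{x\in V^\an\mid |P(x)|\leq\|P\|_M\text{ for all }P\in C[V]\}\ .
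\]
\end{prop}

\begin{proof} Let $a\in V\otimes C'$ satisfy these inequalities, with $C'$ algebraically closed. Since $M=-M$, so does $-a$. By Lemma \ref{basechange}, $|P(\pm a)|\leq\|P\|_{M_{C''}}$ for every extension $C''/C'$ and all $P\in C''[V]$.

Let $P\in C'[V]$ and $m\in M(C'')$. Translation by $m$ preserves $M_{C''}$, so
\[
|P(m\pm a)|\leq\|P(m+\cdot)\|_{M_{C''}}=\|P\|_{M_{C'}}\ .
\]
Thus neither translation by $a$ nor its inverse increases $\|\cdot\|_{M_{C'}}$. The sets $M_{C'}$ and $a+M_{C'}$ therefore define the same seminorm, and they meet by Lemma \ref{shilov}. Over some extension, $a$ is then a difference of two elements of $M$.
\end{proof}

By compactness, it follows that $M$ has a basis of neighbourhoods of the form $\{|P_1|,\dots,|P_j|\leq1\}$ with $\|P_i\|_M<1$.

\subsection{Affinoid neighbourhoods}

Let $\GL_N^\circ$ be the affinoid group of invertible integral matrices. If $\rho\colon G\to\GL_N^\circ$ is a homomorphism, let $G^-\subset G$ be the open subgroup on which all entries of $\rho-1$ have absolute value $<1$.

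\begin{prop}\label{nbhd} Let $M\subset V^\an$ be a compact subgroup. There are closed immersions of algebraic groups $\rho_n\colon V\to\GL_{N_n}$, with unipotent image, such that the affinoid groups $U_n=\rho_n^{-1}(\GL_{N_n}^\circ)$ have the following properties: $M\subset U_n^-$ for all $n$, and every neighbourhood of $M$ contains $U_n$ for $n$ large.
\end{prop}

\begin{proof} Fix coordinates on $V$, and let $M_n$ be the sum of $M$ and the closed polydisc of radius $1/n$. This is a compact subgroup, $\|\cdot\|_{M_n}$ is a norm, and $\|P\|_{M_n}\to\|P\|_M$ for each $P$. By Proposition \ref{convex}, it is enough to find $\rho_n$ such that $M_n\subset U_n^-$ and
\begin{equation}\label{small}
\|P\|_{U_n}\leq(1+1/n)\|P\|_{M_n}\quad\text{whenever }\deg P\leq n\ .
\end{equation}

Choose $t\in C$ and $\kappa>1$ with $\kappa^2|t|<1$ and $\kappa^2|t|^{-n}\leq1+1/n$. By (N1) and the density of $|C^\times|$, the polynomials of degree $\leq n$ have a basis $(e_i)$, adapted to the filtration by degree, with
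\[
\kappa^{-1}\max|\lambda_i|\leq\Big\|\sum\lambda_ie_i\Big\|_{M_n}\leq\kappa\max|\lambda_i|\ .
\]
Write $e_j(a+b)=\sum_ic_{ij}(a)e_i(b)$. Then $(c_{ij})$ is a representation of $V$, and $c_{ij}=\delta_{ij}$ unless $\deg e_i<\deg e_j$. For $m\in M_n(C')$, the polynomial $e_j(m+\cdot)$ has norm $\leq\kappa$ on $(M_n)_{C'}$. By Lemma \ref{basechange} and (N2), $|c_{ij}(m)|\leq\kappa^2$.

Let $\rho_n$ be the conjugate representation $(t^{\deg e_j-\deg e_i}c_{ij})$. Then $M_n\subset U_n^-$, as $\kappa^2|t|<1$. The identity $e_j(a)=\sum_ic_{ij}(a)e_i(0)$ shows that $\rho_n$ is a closed immersion. It also gives $|e_j|\leq\kappa|t|^{-n}$ on $U_n$, which implies \eqref{small}.
\end{proof}

\begin{lemma}\label{fibre} Let $G$ be a commutative affinoid group over $C$. Then $\Spf\OO(G)^\circ$ is a smooth formal group scheme. Its completion $G^\wedge$ along the unit section is a formal group, whose generic fibre $G^\wedge_\eta$ is an open subgroup of $G$. If $\rho\colon G\to\GL_N^\circ$ is a finite homomorphism, then $G^-$ is a finite disjoint union of translates of $G^\wedge_\eta$ by $C$-points.
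\end{lemma}

\begin{proof} We are in characteristic $0$, so $G$ is reduced. By \cite[\S 6.4.3]{BGR}, $\OO(G)^\circ$ is topologically of finite type, and its reduction is reduced. As the residue field is algebraically closed, the formation of $\OO(G)^\circ$ commutes with products. We obtain a flat formal group scheme whose special fibre is reduced, hence smooth.

A finite morphism of affinoids induces a finite morphism of reductions, \cite[\S 6.3.5]{BGR}. So $G^-$ is the tube of a finite subgroup of the special fibre, and the points of that subgroup lift to $\OO_C$ by smoothness.
\end{proof}

\subsection{Rational points}

Call a nonempty compact set $Z\subset V^\an$ a \emph{coset} if every $Z(C')$ is stable under $(z,z',z'')\mapsto z-z'+z''$. Images of cosets under linear maps are cosets, and so are their nonempty intersections with affine subspaces.

\begin{prop}\label{points} Let $C$ be large.
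\begin{enumerate}
\item[(i)] A coset in $\A^{1,\an}$ is a union of closed discs $\{|z-c|\leq s\}$, with $c\in C$ and $s\geq0$.
\item[(ii)] Every coset in $V^\an$ has a $C$-point.
\item[(iii)] If $M,M'\subset V^\an$ are compact subgroups and $M(C)\subset M'(C)$, then $M\subset M'$.
\end{enumerate}
\end{prop}

\begin{proof} (i) As $C$ is spherically complete, any point of the coset $Z$ is the Gauss point of a closed disc $\Delta$ over $C$. Let $b\in\Delta(C')$, and let $(z,z'')$ be the Gauss point of $\Delta_{C'}\times\Delta_{C'}$. Then $z$, $z''$ and $z'=z+z''-b$ all lie over the Gauss point of $\Delta$. Hence $b=z-z'+z''$ lies in $Z$.

(ii) We use induction on $\dim V$. Let $\pi$ be a nonzero linear form. By (i), $\pi(Z)$ contains some $c\in C$, and we apply the induction hypothesis to $Z\cap\pi^{-1}(c)$.

(iii) Replacing $M'$ by $M\cap M'$, we may assume that $M'\subset M$ and $M'(C)=M(C)$. By (ii), every $C$-point of $\pi(M)$ lifts to $M(C)$, and so lies in $\pi(M')$. These points are dense in $\pi(M)$ by (i), so $\pi(M')=\pi(M)$. By induction on $\dim V$, we also have $M'\cap\ker\pi=M\cap\ker\pi$. Now any $m\in M(C')$ has, over some extension, the same image under $\pi$ as some $m'\in M'$. Then $m-m'\in M'$, and so $m\in M'$.
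\end{proof}

\section{The character group of a formal group}

In this section $K$ is arbitrary. Let $F=\Spf\OO_K[[x_1,\dots,x_d]]$ be a formal group, and $V=(\Lie F\otimes K)^\vee$. The generic fibre $F_\eta$ is the open unit polydisc. For $r<1$, the closed polydisc $F_{\leq r}$ of radius $r$ is a subgroup. We write $\|\cdot\|_r$ for the Gauss norm of radius $r$, and $|\cdot|_\spr$ for the spectral radius in a commutative Banach algebra.

\subsection{Distribution algebras}

Define polynomials $P_\alpha\in K[V]$ by
\[
\chi_a(x)=\exp\langle a,\log_F(x)\rangle=\sum_\alpha P_\alpha(a)x^\alpha\ .
\]
Then $P_\alpha=a^\alpha/\alpha!+(\text{terms of lower degree})$, so the $P_\alpha$ form a basis of $K[V]$. Those with $|\alpha|=1$ are the coordinates $a_1,\dots,a_d$.

The identity $\chi_a(x)\chi_a(y)=\chi_a(F(x,y))$ gives $P_\alpha P_\beta=\sum_\gamma c^\gamma_{\alpha\beta}P_\gamma$, where $c^\gamma_{\alpha\beta}\in\OO_K$ is the coefficient of $x^\alpha y^\beta$ in $F(x,y)^\gamma$. It vanishes unless $|\gamma|\leq|\alpha|+|\beta|$. So for $0<s\leq1$, the norm
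\[
\Big\|\sum c_\alpha P_\alpha\Big\|=\max_\alpha|c_\alpha|s^{-|\alpha|}
\]
is submultiplicative. Let $D_s(F)$ be the completion of $K[V]$ for this norm. Its Berkovich spectrum is the compact set
\[
M_s(F)=\{a\in V^\an\mid |P_\alpha(a)|\leq s^{-|\alpha|}\text{ for all }\alpha\}\ .
\]
In particular $M(F)=M_1(F)$ is a compact subgroup. By \cite[Theorem 1.3.1]{Berkovich}, the spectral radius of a polynomial in $D_s(F)$ is its maximum on $M_s(F)$.

For $k\geq1$ and $\lambda>1$, put
\[
N(k,\lambda)=\{a\in V^\an\mid |P_\alpha(a)|\leq\lambda\text{ for }|\alpha|\leq k\}\ .
\]
These affinoid domains form a basis of neighbourhoods of $M(F)$. Note that $M_s(F)\subset N(k,\lambda)$ if $s^{-k}\leq\lambda$.

\subsection{Overconvergence}

\begin{prop}\label{overconv} Let $0<r<1$. There is an integer $k=k(F,r)\geq1$ with the following property. Let $B$ be a commutative Banach $K$-algebra, and let $h\colon K[V]\to B$ be a $K$-algebra homomorphism with
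\[
|h(P_\alpha)|_\spr\leq1/r\quad\text{for }|\alpha|\leq k\ .
\]
Then $\|h(P_\alpha)\|\,r^{|\alpha|}\to0$ as $|\alpha|\to\infty$.
\end{prop}

\begin{proof} The idea is that a $p$-power of $\chi$ is a convergent exponential, and that the root can be extracted by the binomial series, starting from a truncation of $\chi$.

Let $T=K\{r^{-1}x\}$ be the algebra of functions on $F_{\leq r}$. Write $\ell=\langle a,\log_F(x)\rangle=\sum a_i\ell_i(x)$, with $\ell_i\in T$. Choose $n$ with $|p|^nr^{-1}\max\|\ell_i\|_r\leq|p|^2$, and put $\epsilon=|p|^{n+2}$. Choose $J$ with $r^J\leq\epsilon$ and $|p|^J\leq\epsilon r$. Define elements of $K[V]\otimes_KT$ by
\[
Q=\sum_{|\alpha|\leq J}P_\alpha x^\alpha\ ,\qquad E=\sum_{j\leq J}\frac{(-p^n\ell)^j}{j!}\ ,\qquad y=Q^{p^n}E-1\ .
\]

We first estimate $y$ in $D_1(F)\{r^{-1}x\}$. The series $\chi=\sum P_\alpha x^\alpha$ converges there, with $\|\chi\|\leq1$ and $\|\chi-Q\|\leq\epsilon r$. As $\|p^n\ell\|\leq|p|^2$ and $|j!|\geq|p|^j$, the series $\exp(-p^n\ell)$ also converges, has norm $\leq1$, and differs from $E$ by at most $\epsilon r$. Since $\chi^{p^n}\exp(-p^n\ell)=1$, we get $\|y\|\leq\epsilon r$. This means that, for some $k\geq J$,
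\[
y=\sum_{|\beta|\leq k}P_\beta\,g_\beta(x)\ ,\qquad\|g_\beta\|_r\leq\epsilon r\ .
\]
We claim that this $k$ has the required property.

Given $h$, we work in $B\{r^{-1}x\}$, where the spectral radius is a continuous submultiplicative ultrametric seminorm. The hypothesis gives
\[
|h(y)|_\spr\leq\epsilon\ ,\qquad|h(Q)|_\spr\leq1\ ,\qquad|p^nh(\ell)|_\spr\leq|p|^2\ .
\]
Thus $\exp(-p^nh(\ell))$ converges, and its difference from $h(E)$ has spectral radius $\leq\epsilon$. Hence
\[
z=h(Q)^{p^n}\exp(-p^nh(\ell))-1
\]
satisfies $|z|_\spr\leq|p|^{n+2}$. As $\big|\binom{-1/p^n}{j}\big|\leq|p|^{-(n+1)j}$, the binomial series $(1+z)^{-1/p^n}$ converges.

The element $\chi'=h(Q)(1+z)^{-1/p^n}$ of $B\{r^{-1}x\}$ has constant term $1$, and its $p^n$-th power is $\exp(p^nh(\ell))$. In $B[[x]]$ there is only one such root, namely $\sum h(P_\alpha)x^\alpha$. So the latter series converges in $B\{r^{-1}x\}$.
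\end{proof}

\begin{cor}\label{Mr} For $r<1$, the set $M_r(F)$ is a neighbourhood of $M(F)$.
\end{cor}

\begin{proof} Apply the proposition to the residue field of a point $a\in N(k(F,r),1/r)$. It shows that evaluation at $a$ is bounded on $D_r(F)$, so $a\in M_r(F)$.
\end{proof}

\subsection{Full faithfulness}

Let $F'$ be a second formal group, with associated objects $V'$ and $P'_\beta$. A linear map $u\colon V'\to V$ is the codifferential of a unique homomorphism $\varphi=(\varphi_i)\colon F_K\to F'_K$ of formal groups over the field $K$.

\begin{prop}\label{integral} If $u(M_s(F'))\subset M(F)$ for some $0<s\leq1$, then all coefficients of the $\varphi_i$ have absolute value $\leq s$.
\end{prop}

\begin{proof} Write $\varphi(x)^\beta=\sum_\alpha\varphi_{\beta\alpha}x^\alpha$. Comparing coefficients in $\chi_{u(a')}(x)=\chi'_{a'}(\varphi(x))$ gives
\[
P_\alpha\circ u=\sum_\beta\varphi_{\beta\alpha}P'_\beta\ .
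\]
Let $h\colon K[V]\to D_s(F')$ be composition with $u$. By hypothesis, $|h(P_\alpha)|_\spr\leq1$ for all $\alpha$. For each $r<1$, Proposition \ref{overconv} gives
\[
r^{|\alpha|}\max_\beta|\varphi_{\beta\alpha}|s^{-|\beta|}\longrightarrow0\ .
\]
So $\varphi_i$ converges on $F_{\leq r}$, and $\|\varphi_i^n\|_r\,s^{-n}$ is bounded independently of $n$. As the Gauss norm is multiplicative, $\|\varphi_i\|_r\leq s$. Now let $r\to1$.
\end{proof}

\begin{proof}[Proof of Theorem A] A homomorphism $F\to F'$ is determined by its derivative, and it pulls characters back to characters. Conversely, a morphism of pairs comes from a homomorphism over $\OO_K$, by Proposition \ref{integral} with $s=1$.

Suppose that a nonzero linear form $w$ vanishes on $M(F)$. For every $v\in V$, the map $a\mapsto a+w(a)v$ fixes $M(F)$. It then comes from an endomorphism of $F$, and so preserves the $\OO_K$-lattice $(\Lie F)^\vee$. This is impossible for $v$ large.
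\end{proof}

\subsection{Recovering the points}

The next result is not used later, but it makes the inverse functor explicit.

\begin{prop}\label{fourier} Every germ of an analytic function along $M(F)$ has a unique expansion $\sum c_\alpha P_\alpha$ with $\limsup|c_\alpha|^{1/|\alpha|}<1$, and every such series defines a germ. Consequently, $F_\eta(K)$ is the group of germs $\psi$ with $\psi(0)=1$ and $\psi(a+b)=\psi(a)\psi(b)$.
\end{prop}

\begin{proof} If $s^{-k}\leq\lambda$, the identity of $K[V]$ extends to a bounded map $\OO(N(k,\lambda))\to D_s(F)$. By Proposition \ref{overconv}, it also extends to a bounded map $D_r(F)\to\OO(N(k(F,r),1/r))$. Polynomials are dense in all of these algebras. So the maps induce mutually inverse isomorphisms between the ring of germs and $\bigcup_{s<1}D_s(F)$.

For the last statement, apply this to $F\times F$, and use $P_\gamma(a+b)=\sum_{\alpha+\beta=\gamma}P_\alpha(a)P_\beta(b)$. The conditions on $\psi$ become $c_0=1$ and $c_{\alpha+\beta}=c_\alpha c_\beta$. They say that $c_\alpha=\xi^\alpha$ for a point $\xi$ of the open unit polydisc.
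\end{proof}

\section{Construction of formal groups}

In this section $M\subset V^\an$ is a compact subgroup over $C$, and $W=V^\vee$.

\subsection{Approximation}

\begin{prop}\label{approx} Let $U=U_n$ be one of the groups of Proposition \ref{nbhd}. There is a formal group $F$ over $\OO_C$ with $\Lie F\otimes C=W$ such that:
\begin{enumerate}
\item[(i)] $M(F)$ is a neighbourhood of $M$.
\item[(ii)] $M(F)\subset U$.
\item[(iii)] If $\xi$ is a point of $F_\eta$ with $\log_F\xi=0$, and $\chi_a(\xi)=1$ for all $a\in M$, then $\xi=0$.
\end{enumerate}
\end{prop}

\begin{proof} \emph{Construction of $F$.} Let $E=U^\wedge$, with coordinates $y$. Then $\Lie E\otimes C=V$, and $\log_E$ is the inclusion $E_\eta\subset V^\an$. The characters of $E$ are therefore parametrized by $W$. Write
\[
\exp\langle\log_E(y),w\rangle=\sum_\alpha Q_\alpha(w)y^\alpha\ ,\qquad Q_\alpha\in C[W]\ .
\]

By Lemma \ref{fibre}, $U^-$ is a finite union of translates of $E_\eta$. Choose $m_1,\dots,m_q\in V$ representing those translates which meet $M$. Choose $e\geq0$ with $p^em_j\in E_\eta$ for all $j$. As $M$ is compact, there is $r<1$ such that all $p^em_j$ lie in $E_{\leq r}$, and
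\begin{equation}\label{cover}
M\subset\bigcup_j\big(m_j+\{|y|<r\}\big)\ .
\end{equation}

Let $k=k(E,r)$, and choose $t\in C$ with $|t|<1$ and $|t|^k\geq r$. Multiplication by $\sum Q_\alpha(w)(ty)^\alpha$ on $C[y]/(y)^{k+1}$ is a unipotent representation of $W$. It is a closed immersion, and its nonzero off-diagonal entries are the $t^{|\alpha|}Q_\alpha$ with $1\leq|\alpha|\leq k$. The preimage of the integral matrices is the affinoid group
\[
N=\{w\in W^\an\mid |t^{|\alpha|}Q_\alpha(w)|\leq1\text{ for }|\alpha|\leq k\}\ .
\]
On $N$ we have $|Q_\alpha|\leq1/r$ for $|\alpha|\leq k$. By Proposition \ref{overconv}, applied to $E$ and $B=\OO(N)$, the series $\sum Q_\alpha(w)y^\alpha$ converges on $N\times E_{\leq r}$. It is multiplicative in $w$, as this holds formally in $y$. So every $b\in E_{\leq r}(C')$ defines a homomorphism
\[
\psi_b\colon N_{C'}\to\Gm\ ,\qquad\psi_b(w)=\sum_\alpha Q_\alpha(w)y(b)^\alpha\ .
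\]
Its derivative is $\log_E(y(b))=b$, so its Taylor series at the origin is $\exp\langle b,w\rangle$.

Now consider the Kummer covering
\[
G=\{(w,z_1,\dots,z_q)\in N\times\Gm^q\mid z_j^{p^e}=\psi_{p^em_j}(w)\text{ for all }j\}\ .
\]
This is an affinoid group, finite \'etale over $N$. We put $F=G^\wedge$. Then $\Lie F\otimes C=W$, and $\log_F$ is the projection to $W^\an$. By Lemma \ref{fibre}, $F_\eta$ is the identity component of the preimage $G^-$ of $N^-$. We use $w$ as a formal coordinate at the identity of $G$. The Taylor series of $z_j$ is $\exp\langle m_j,w\rangle$.

\emph{Proof of (i) and (iii).} Let $a=m_j+b$ with $b\in E_{\leq r}(C')$. Then $z_j\psi_b$ is a homomorphism $G_{C'}\to\Gm$ with Taylor series $\exp\langle a,w\rangle$. As $G$ is an affinoid group, this homomorphism has absolute value $1$. Its restriction to $F_\eta$, which is $\chi_a$, therefore has integral coefficients. So $M(F)$ contains the right side of \eqref{cover}, which proves (i).

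If $\xi=(0,z_1,\dots,z_q)$, then $\chi_a(\xi)=z_j$ for $a$ as above. Every $j$ occurs for some $a\in M$, which proves (iii).

\emph{Proof of (ii).} Give $\OO(U)$ its supremum norm, and let $\mathscr{D}$ be its Banach dual. Convolution makes $\mathscr{D}$ a commutative Banach algebra. Since $U$ is a Weierstrass domain, polynomials are dense in $\OO(U)$. The moment map
\[
\mathscr{D}\to C[[w]]\ ,\qquad\mu\mapsto\hat\mu=\sum_\alpha\mu(a^\alpha)\frac{w^\alpha}{\alpha!}
\]
is therefore an injective ring homomorphism. We identify $\mathscr{D}$ with its image.

The Dirac measure at $m_j$ is then $\exp\langle m_j,w\rangle$. The functional which takes $f$ to the coefficient of $y^\alpha$ in $f|_{E_\eta}$ is $Q_\alpha(w)$. Thus $C[W]\subset\mathscr{D}$, and each $Q_\alpha$ has norm $\leq1$ in $\mathscr{D}$. Consider the Weierstrass domain
\[
N'=\{w\mid |t^{|\alpha|-1}Q_\alpha(w)|\leq1\text{ for }1\leq|\alpha|\leq k\}\subset N^-\ .
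\]
Its defining polynomials have norm $\leq1$ in $\mathscr{D}$, so the inclusion $C[W]\subset\mathscr{D}$ extends to a bounded homomorphism $\OO(N')\to\mathscr{D}$. By continuity, it takes each function to its Taylor series at $0$.

Let $G'\subset G$ be the preimage of $N'$. Sending $z_j$ to the Dirac measure at $m_j$, we extend this map to a bounded homomorphism
\[
\OO(G')\to\mathscr{D}\ ,
\]
which is again given by Taylor expansion at the identity. As $G'\subset G^-$, the connected component of the identity in $G'$ is contained in $F_\eta$.

Let $a\in M(F)(C')$. Restrict $\chi_a$ to this component and extend it by zero, to obtain an element of $\OO(G')\hat\otimes C'$. Its image in $\mathscr{D}\hat\otimes C'$ is a bounded $C$-linear map $\mu\colon\OO(U)\to C'$ with $\hat\mu=\exp\langle a,w\rangle$. In other words, $\mu(P)=P(a)$ for every polynomial $P$. Apply this to all powers of a matrix entry of $\rho_n$. These have norm $\leq1$ on $U$, so each entry has absolute value $\leq1$ at $a$. This says that $a\in U$.
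\end{proof}

Combining this with Proposition \ref{nbhd}, we can choose formal groups $F_1,F_2,\dots$ with $\Lie F_n\otimes C=W$, each satisfying (i) and (iii), such that
\begin{equation}\label{tower}
M(F_n)\text{ is a neighbourhood of }M(F_{n+1})\ ,\qquad\bigcap_nM(F_n)=M\ .
\end{equation}
By Theorem A, the identity of $W$ integrates to homomorphisms $F_n\to F_{n+1}$.

\subsection{Groups of formal type}

Recall that an affinoid domain $G_1\subset G_2$ is relatively compact if the induced map of reductions has finite image.

\begin{lemma}\label{formaltype} A commutative analytic group over $C$ is of formal type if and only if it is an increasing union of open subgroups $(F_n)_\eta$, where the $F_n$ are formal groups and $(F_n)_\eta\subset(F_{n+1})_{\leq r_n}$ for some $r_n<1$.
\end{lemma}

\begin{proof} Let $G=\bigcup G_n$ be of formal type, and put $F_n=G_n^\wedge$. The identity component $G_n^0$ has connected reduction, so it lies in $(F_{n+1})_\eta$. Being compact, it lies in some $(F_{n+1})_{\leq r_n}$. The group $G$ is a disjoint union of translates of the open subgroup $\bigcup G_n^0=\bigcup(F_n)_\eta$, and hence equals it. For the converse, use suitable closed polydiscs in the $(F_n)_\eta$.
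\end{proof}

\begin{proof}[Proof of Theorem C] Let $G=\bigcup(F_n)_\eta$ be as in the lemma. A character of a polydisc is determined by its derivative, so $M(G)=\bigcap_nM(F_n)$, which is a compact subgroup. For $r_n<s<1$, the points of $M_s(F_{n+1})$ give characters of $(F_{n+1})_{\leq r_n}$ bounded by $1$, and so lie in $M(F_n)$. By Corollary \ref{Mr}, $M(F_n)$ is a neighbourhood of $M(G)$.

Let $G'=\bigcup(F'_m)_\eta$ be a second group, and let $u$ be a linear map with $u(M(G'))\subset M(G)$. For each $n$, compactness gives $u(M(F'_m))\subset M(F_n)$ for $m$ large. By Theorem A we get homomorphisms $(F_n)_\eta\to G'$. They are determined by their derivatives, so they glue to a homomorphism $G\to G'$. This proves full faithfulness.

Now let $(V,M)$ be any pair, and choose $F_n$ as in \eqref{tower}. Since $M(F_n)$ is a neighbourhood of $M(F_{n+1})$, it contains $M_s(F_{n+1})$ for some $s<1$. By Proposition \ref{integral}, the map $(F_n)_\eta\to(F_{n+1})_\eta$ has image in $(F_{n+1})_{\leq s}$. It is \'etale, because it is an isomorphism on Lie algebras.

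A point $\xi$ in its kernel has logarithm $0$, and $\chi_a(\xi)=1$ for all $a\in M(F_{n+1})\supset M$. By Proposition \ref{approx}(iii), $\xi=0$. So the map is an open immersion. The union of the $(F_n)_\eta$ is a group of formal type, with character group $M$.
\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{cosets} Over a spherically complete field, a decreasing sequence of cosets of $\OO_C$-lattices in a finite-dimensional vector space has nonempty intersection.
\end{lemma}

\begin{proof} The images under a nonzero linear form are nested closed discs, so they have a common point. The fibres over this point are nested cosets of $\OO_C$-lattices in a space of smaller dimension, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem B] Let $C$ be large, and assume that $M$ spans. Choose $F_n$ as in \eqref{tower}. Using the logarithm, we regard $A_n=\OO(F_n)$ as a subring of $C[[w]]$, the ring of formal functions on $W$. Then $A_1\supset A_2\supset\cdots$, and $a\in M(F_n)$ if and only if $\exp\langle a,w\rangle$ lies in the base change of $A_n$. We will show that $\bigcap A_n$ is a power series ring.

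The lattices $L_n=\Lie F_n\subset W$ increase, so the corresponding norms $\|\cdot\|_n$ decrease. We have $|\langle a,w\rangle|\leq\|w\|_n$ for $a\in M\subset M(F_n)$. As $M$ spans, $\lim_n\|\cdot\|_n$ is again a norm. By (N1) it has an orthonormal basis, which spans a lattice $L$. Then $c_nL\subset L_n\subset L$ for some $c_n\in C$ with $|c_n|\to1$. The dual lattices in $V$ satisfy
\begin{equation}\label{pinch}
\omega\subset\omega_n\subset c_n^{-1}\omega\ .
\end{equation}

Let $I$ be the maximal ideal of $C[[w]]$, and let $A_n^{(j)}$ be the image of $A_n$ modulo $I^{j+1}$. If $f\in\bigcap_nA_n^{(j)}$, its lifts to $A_n^{(j+1)}$ form a coset of the lattice $\Sym^{j+1}\omega_n$. By Lemma \ref{cosets}, $f$ lifts to $\bigcap_nA_n^{(j+1)}$. Each $A_n$ is $I$-adically closed. So, starting from a basis of $\omega$, we obtain $x_1,\dots,x_d\in I\cap\bigcap_nA_n$ whose linear terms form that basis.

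We claim that for every extension $C'/C$,
\begin{equation}\label{intersection}
\bigcap_n\OO\big((F_n)_{\OO_{C'}}\big)=\OO_{C'}[[x_1,\dots,x_d]]\quad\text{in }C'[[w]]\ .
\end{equation}
The inclusion $\supset$ is clear. Suppose that $f$ lies in the left side and vanishes to order $j$. Its term of degree $j$ lies in $\Sym^j\omega_n\otimes\OO_{C'}$ for all $n$, and hence in $\Sym^j\omega\otimes\OO_{C'}$ by \eqref{pinch}. After subtracting an integral form of degree $j$ in the $x_i$, it vanishes to order $j+1$. Induction on $j$ proves \eqref{intersection}.

The same argument applies to the groups $F_n\times F_n$. It shows that $x_i(w+w')$ is a power series in $x(w)$ and $x(w')$ with integral coefficients. We have thus defined a formal group $F$ with $\OO(F)=\OO_C[[x_1,\dots,x_d]]$. By \eqref{intersection}, $M(F)=\bigcap M(F_n)=M$. Together with Theorem A, this proves the first statement.

For the converse, let $C$ be algebraically closed, and assume that every spanning pair comes from a formal group. Given a finite-dimensional normed space $W$, put
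\[
M=\{a\in V^\an\mid |\langle a,w\rangle|\leq|p|^{1/(p-1)}\|w\|\text{ for all }w\in W\}\ ,
\]
and write $M=M(F)$. Let $C'/C$ be large. Then $W\otimes C'$ has an orthonormal basis for the tensor product norm, and in this basis $M_{C'}=M(\hGa^d)$. By Theorem A, $\Lie F\otimes\OO_{C'}$ is the unit ball of $W\otimes C'$. So any basis of $\Lie F$ is an orthonormal basis of $W$.

In dimension one, this gives $|C^\times|=\R_{>0}$. If $C$ were not spherically complete, it would have a proper immediate extension. A two-dimensional subspace of that extension has no orthonormal basis, a contradiction.
\end{proof}

\section{Applications}

In this section $C$ is large, and $\Lambda(F)=M(F)(C)=\Hom(F,\hGm)$.

\subsection{Limits of $p$-divisible groups}

If $F$ is $p$-divisible of height $h$, then $M(F)$ is the Tate module of the dual of $F$, a free $\Z_p$-module of rank $h$. By \cite[Theorem B]{SW}, recalled in the introduction, every finitely generated $\Z_p$-submodule $T$ spanning $V$ is the character group of a $p$-divisible formal group $F_T$. By Theorem A, therefore, $F$ has finite height if and only if $M(F)$ is a finitely generated $\Z_p$-module.

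\begin{cor}\label{limit} The functor $F\mapsto(V,\Lambda(F))$ is fully faithful. In the category of formal groups over $\OO_C$,
\[
F=\varprojlim_TF_T\ ,
\]
where $T$ runs through the finitely generated $\Z_p$-submodules of $\Lambda(F)$ which span $V$.
\end{cor}

\begin{proof} Let $u\colon V\to V'$ be linear with $u(\Lambda(F))\subset\Lambda(F')$. Apply Proposition \ref{points}(iii) to $M(F)$ and $M(F)\cap u^{-1}M(F')$. It gives $u(M(F))\subset M(F')$, so the first statement follows from Theorem A.

Applying Proposition \ref{points}(iii) to the intersection of $M(F)$ with a hyperplane shows that $\Lambda(F)$ spans $V$. So the $T$ form a filtered system with union $\Lambda(F)$. A compatible system of maps $F'\to F_T$ is then a linear map $V\to V'$ taking $\Lambda(F)$ into $\Lambda(F')$, that is, a map $F'\to F$.
\end{proof}

\subsection{Dimension one}

\begin{lemma}\label{line} The map $M\mapsto M(C)$ is a bijection from compact subgroups of $\A^{1,\an}$ to lattices in $C$. Moreover, $M(C)$ is dense in $M$.
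\end{lemma}

\begin{proof} Density and injectivity follow from Proposition \ref{points}. Let $\varrho$ be the supremum of the radii of the discs contained in $M$. Since $M$ is a closed subgroup, Proposition \ref{points}(i) shows that it contains the closed disc of radius $\varrho$ around $0$. Hence $M$ is the union of the closed discs of radius $\varrho$ around the points of $\Lambda=M(C)$. The resulting surjection $M\to\Lambda/B_\varrho$ is continuous, because open discs are open in $\A^{1,\an}$. So $\Lambda$ is a lattice of radius $\varrho$.

Conversely, let $\Lambda$ be a lattice of radius $\varrho$. For $s>\varrho$, the group $\Lambda+B_s$ is a finite union of closed discs, and so defines a compact subgroup of $\A^{1,\an}$. The intersection of these subgroups has $C$-points $\Lambda$, since $\Lambda/B_\varrho$ is closed in $C/B_\varrho$.
\end{proof}

A one-dimensional formal group law comes with a coordinate, which identifies $V$ with $C$.

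\begin{lemma}\label{capacity} For every one-dimensional formal group law $F$, the lattice $\Lambda(F)$ has capacity $|p|^{1/(p-1)}$.
\end{lemma}

\begin{proof} Recall that $|n!|\geq|p|^{n/(p-1)}$ and $|n!|^{1/n}\to|p|^{1/(p-1)}$. The monic polynomial $n!P_n$ is bounded by $|n!|$ on $M(F)$, which gives the upper bound.

Conversely, let $Q$ be monic of degree $n$. The coefficient of $P_{nm}$ in $Q^m$ is $(nm)!$, so the norm of $Q^m$ in $D_1(F)$ is at least $|p|^{nm/(p-1)}$. Hence $\|Q\|_{M(F)}=|Q|_\spr\geq|p|^{n/(p-1)}$. As $\Lambda(F)$ is dense in $M(F)$, this gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem D] The statements on isomorphism classes and homomorphisms follow from Theorem B, Corollary \ref{limit} and Lemma \ref{line}. In particular, two laws are strictly isomorphic if and only if they have the same lattice.

If $\Lambda$ has capacity $|p|^{1/(p-1)}$, then it is nonzero, so $c\Lambda=\Lambda(F)$ for some law $F$ and some $c\in C^\times$. Lemma \ref{capacity} gives $|c|=1$, and we can rescale the coordinate of $F$ to make $c=1$.

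The statement on heights was noted before Corollary \ref{limit}. Finally, $\log_F$ is bounded if and only if $\Hom(F,\hGa)\neq0$. This holds if and only if $\Lambda(F)$ contains a disc of positive radius, which means that its radius is positive.
\end{proof}

\begin{cor}\label{endo} The endomorphism rings of the one-dimensional formal groups over $\OO_C$ with unbounded logarithm are exactly the compact subrings of $C$. In particular, if $t\in C$ is transcendental over $\Q_p$ and $|t|<1$, there is such a group $F$ with $\End(F)=\Z_p[[t]]$, for which $\Hom(F,\hGm)$ is free of rank one over $\Z_p[[t]]$.
\end{cor}

\begin{proof} If the logarithm is unbounded, then $\Lambda=\Lambda(F)$ is compact. The ring $\End(F)=\{c\mid c\Lambda\subset\Lambda\}$ is closed in $C$, and contained in $\lambda^{-1}\Lambda$ for any nonzero $\lambda\in\Lambda$. So it is compact.

Conversely, a compact subring $R$ is a lattice of radius $0$, and $\{c\mid cR\subset R\}=R$. For the example, evaluation at $t$ embeds the power series ring over $\Z_p$ into $C$, by Weierstrass preparation.
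\end{proof}

\end{document}
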